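\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\def\CC{{\mathbb C}}
\def\LL{{\mathbb L}}
\def\PP{{\mathbb P}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\G{{\Gamma}}
\def\bs{\backslash}
\def\Ccal{{\mathcal C}}
\def\Ecal{{\mathcal E}}
\def\Gcal{{\mathcal G}}
\def\Kcal{{\mathcal K}}
\def\Ocal{{\mathcal O}}
\def\Ucal{{\mathcal U}}
\def\Xcal{{\mathcal X}}
\def\Zcal{{\mathcal Z}}
\def\gfrak{{\mathfrak g}}
\def\hfrak{{\mathfrak h}}
\def\git{/\!\!/}
\newcommand\im{\operatorname{Im}}
\newcommand\rk{\operatorname{rk}}
\newcommand\sym{\operatorname{Sym}}
\newcommand\SL{\operatorname{SL}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

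\begin{document}
\title{The period map for cubic fourfolds with nonsimple singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the work of Voisin, Looijenga and Laza, cubic fourfolds with at most simple singularities are classified by their periods. We extend this classification to all cubic fourfolds with $1$-Du Bois singularities, isolated or not. Such a fourfold is determined up to projective equivalence, whether or not its orbit is closed, by its local monodromy group and the periods of its complement. The data that occur are read off from the subgraphs of a Vinberg diagram. Injectivity persists for all cubic fourfolds with at most unimodal singularities, the unstable ones included. It fails for semistable cubic fourfolds with a bimodal singularity.
\end{abstract}
\maketitle

\section*{Introduction}
Voisin \cite{voisin} proved that a nonsingular cubic fourfold can be recovered from its periods. Looijenga \cite{L09} and Laza \cite{laza} found which periods occur, confirming a conjecture of Hassett: once simple singularities are admitted, the moduli space is the complement of a locally symmetric hypersurface in a locally symmetric variety of dimension $20$. They also identified the GIT compactification of that moduli space with a compactification defined by automorphic forms.

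This last result says rather little about a cubic with worse singularities, because a GIT quotient only sees closed orbits. For instance, the cubics with a point of type $\tilde E_6$ depend on $13$ moduli, of which the quotient retains one, the $j$-invariant of the singularity. The same is true of the extended period map to the Baily-Borel compactification. By Park \cite{park}, that extension exists precisely at the cubics with \emph{$1$-Du Bois singularities}, that is, with minimal exponent at least $2$. These include the double suspensions of the simple elliptic, cusp and degenerate cusp hypersurface singularities, of double curves and of pinch points.

A singular cubic $Y$ has many more periods than these extensions record. Its local monodromy group $W$ is a reflection group in the primitive lattice of a nearby smooth cubic. The $W$-invariant classes make up the fifth rational homology of $\PP^5-Y$, and over these we can integrate the $5$-form that has a double pole along $Y$. We call the pair consisting of $W$ and this linear form the \emph{period point} of $Y$. If $Y$ has simple singularities, it amounts to the usual period point.

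The purpose of this paper is to show that the Torelli theorem and the description of the image both extend to all $1$-Du Bois cubic fourfolds. The image is governed by the graph with $24$ vertices that Looijenga used to enumerate the boundary strata. Every full subgraph without components of finite type contributes a hyperplane complement, and the empty subgraph gives back the theorem of Looijenga and Laza.

One would like to have injectivity for all semistable cubics, but that turns out to be false. In Arnold's hierarchy we locate the transition exactly. Injectivity holds for all cubics with at most unimodal singularities, even for the unstable ones, and it fails for semistable cubics with a bimodal singularity of type $J_{3,0}$. For the cubics with one of the fourteen exceptional unimodal singularities we prove injectivity only and do not determine the image.

The theorem of Voisin, Looijenga and Laza is an input of our proof. The other main input is Looijenga's invariant theory for generalized root systems \cite{L80}, which he used to describe the deformations of simple elliptic and cusp singularities \cite{L81}. His local analysis at a cubic with three points of type $\tilde E_6$ in \cite[\S 7]{L09} is the closest precedent. What allows us to treat all $1$-Du Bois cubics at once, without inspecting their singularities, is that the cubics with a nonsimple singularity have codimension at least three. Maps, line bundles and exact sequences can be extended across such a locus. For the exceptional singularities we adapt the homotopy argument of Varchenko and Givental \cite{vg}. Torelli theorems for these singularities themselves are in \cite{L84} and \cite{hertling}.

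The paper is organized as follows. Section 1 defines the set that will be the image and proves two lemmas on the hyperbolic lattice. Section 2 derives local models from \cite{L80}. In Section 3 we define the period point and state the main theorem. Section 4 collects the extension arguments, and Section 5 proves the theorem for $1$-Du Bois cubics. The exceptional singularities are treated in Section 6, and the counterexample is given in Section 7.

\section{The primitive lattice and its admissible pairs}
The primitive lattice of a cubic fourfold is $\Lambda=U\perp\Lambda_1$, where $\Lambda_1=U\perp 2E_8\perp A_2$ has signature $(19,1)$. Let $e,e^*$ be the standard isotropic basis of the first summand. A \emph{root} is a vector $r$ with $r\cdot r=2$. A vector $h$ is \emph{special} if $h\cdot h=6$ and $h\cdot\Lambda\subset 3\ZZ$. Fix a component $\Ccal$ of the set of $y\in\Lambda_1\otimes\RR$ with $y\cdot y<0$. The vectors
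\begin{equation}\label{eq:tube}
\omega=c\big(e^*+z-\tfrac12(z\cdot z)e\big),\qquad c\in\CC^\times,\quad z\in\Lambda_1\otimes\CC,\quad \im z\in\Ccal,
\end{equation}
form a component $\LL$ of the set defined by $\omega\cdot\omega=0$, $\omega\cdot\bar\omega<0$. Let $\dot\LL\subset\LL$ be the set of $\omega$ that are perpendicular to no special vector. Let $\G$ be the group of isometries of $\Lambda$ that preserve $\LL$ and act trivially on $\Lambda^*/\Lambda\cong\ZZ/3$. It is transitive on the primitive isotropic vectors.

The reflections in the roots and special vectors of $\Lambda_1$ generate a group that acts properly on $\Ccal$. By \cite{vinberg} and \cite[\S 1]{L09} it has a closed chamber
\[
\overline C=\{y\in\Lambda_1\otimes\RR : y\cdot b\le 0\text{ for all }b\in B\}\subset\overline\Ccal,
\]
where $B$ consists of $12$ special vectors and $24$ roots with pairwise nonpositive products. The roots form a subset $B_\ell$ whose Dynkin graph is the complete bipartite graph $K_{3,3}$ with two extra vertices on every edge.

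By a \emph{root basis} we mean a finite set $\Pi$ of roots of $\Lambda_1$ with pairwise nonpositive products, such that some $y\in\Ccal$ has $y\cdot\alpha<0$ for all $\alpha\in\Pi$. It may be linearly dependent. Its reflections generate a Coxeter group $W_\Pi$ acting on $\Lambda_1$. We write $W(\Pi)\subset\G$ for the larger group generated by the reflections in the roots $\alpha+ne$, with $\alpha\in\Pi$ and $n\in\ZZ$.

A root basis $\Sigma$ is \emph{essential} if none of its components is of finite type. Let $L_\Sigma\subset\Lambda$ be the fixed lattice of $W(\Sigma)$. So $L_\emptyset=\Lambda$, and otherwise $L_\Sigma=\ZZ e\oplus(\Sigma^\perp\cap\Lambda_1)$. For $\Sigma\neq\emptyset$ put
\[
\Kcal_\Sigma=\Big\{\nu=\sum_{\alpha\in\Sigma}n_\alpha\alpha\ :\ n_\alpha>0\text{ and }\nu\cdot\alpha\le 0\text{ for all }\alpha\in\Sigma\Big\}\subset\overline\Ccal-\{0\}.
\]
This set is nonempty for each component of $\Sigma$ \cite[Thm.~4.3]{kac}. Two perpendicular nonzero vectors of $\overline\Ccal$ are isotropic and proportional. So there are two cases. In the \emph{hyperbolic case}, $\Sigma$ is connected and $\Kcal_\Sigma\subset\Ccal$. In the \emph{affine case}, all components are affine and $\Kcal_\Sigma$ is an isotropic ray perpendicular to $\Sigma$.

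\begin{definition}\label{def:adm}
Let $\Sigma\subset B_\ell$ be essential, possibly empty. Let $\lambda:L_\Sigma\to\CC$ be a homomorphism that is the inner product with some element of $\LL$ and that vanishes on no special vector. Its kernel is positive definite, so the reflections in the roots of that kernel generate a finite group $W_\lambda$. Put $W=W(\Sigma)\times W_\lambda$. The pairs $(W,\lambda|\Lambda^W)$ so obtained and their $\G$-translates are called \emph{admissible}.
\end{definition}

For $\Sigma\ne\emptyset$, a homomorphism $\lambda$ comes from $\LL$ if and only if $\lambda(e)\ne0$ and, in the affine case, $\im(\lambda(\nu)/\lambda(e))<0$ for $\nu\in\Kcal_\Sigma$. This is seen by replacing $z$ by $z+is\nu$ with $s\gg0$.

The next two lemmas explain the role of $B_\ell$.

\begin{lemma}\label{lemma:walls}
Let $\Sigma\neq\emptyset$ be an essential root basis. Suppose that every root or special vector of $\Lambda_1$ that is perpendicular to an element of $\Kcal_\Sigma$ either lies in $W_\Sigma\Sigma$ or is perpendicular to $\Sigma$. Then an isometry of $\Lambda_1$ that preserves $\Ccal$ takes $\Sigma$ into $B_\ell$.
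\end{lemma}
\begin{proof}
Choose an integral $\nu\in\Kcal_\Sigma$. Choose $\rho\in\Ccal$ on no reflection hyperplane and with $\rho\cdot\alpha<0$ for all $\alpha\in\Sigma$. For $\alpha\in\Sigma$, let $\sigma_s$ be the segment that joins $\rho+s\nu$ to its orthogonal projection on $\alpha^\perp$.

We claim that for $s\gg0$ a reflection hyperplane $r^\perp$ that meets $\sigma_s$ also meets $\Kcal_\Sigma$. In the hyperbolic case, $s^{-1}\sigma_s$ converges to a compact segment in $\Kcal_\Sigma\subset\Ccal$, and the hyperplanes are locally finite on $\Ccal$. In the affine case, $y\cdot\nu=\rho\cdot\nu$ on $\sigma_s$, while $y\cdot y\to-\infty$. If $y\in r^\perp$, the reverse Cauchy-Schwarz inequality in $r^\perp$ gives $|y\cdot y|(r\cdot\nu)^2\le (r\cdot r)(y\cdot\nu)^2$. Hence the integer $r\cdot\nu$ is zero.

If $r\perp\Sigma$, then $r\cdot y=r\cdot\rho\neq0$ on $\sigma_s$. So $r\in W_\Sigma\Sigma$. But $\sigma_s$ lies in the closed chamber of $W_\Sigma$ and touches only the wall $\alpha^\perp$, so $r=\pm\alpha$. Thus every $\alpha\in\Sigma$ defines a wall of the chamber of the full reflection group that contains $\rho+s\nu$.
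\end{proof}

\begin{lemma}\label{lemma:deep}
Let $\Sigma\subset B_\ell$ be essential and nonempty, and let $\Xi\subset\Ccal$ be compact. Then the following holds for $N$ large. Suppose that $y=y_1+\sum_{\alpha\in\Sigma}t_\alpha\alpha$ with $y_1\in\Xi$, and that $t_\alpha>N$ and $y\cdot\alpha\le0$ for all $\alpha\in\Sigma$. Then $y\in\Ccal$. Moreover, a root or special vector of $\Lambda$ that is perpendicular to a vector \eqref{eq:tube} with $\im z=y$ lies in $W_\Sigma\Sigma+\ZZ e$ or in $L_\Sigma$.
\end{lemma}
\begin{proof}
Put $\Sigma^*=B\cap\Sigma^\perp$. There is a product $w$ of reflections in $\Sigma^*$ with $wy_1\cdot b\le 0$ for all $b\in\Sigma^*$. Since $\Xi$ is compact, $w$ can be taken from a fixed finite set. The vector $wy=wy_1+\sum t_\alpha\alpha$ has nonpositive product with the elements of $\Sigma\cup\Sigma^*$. For $N$ large it has negative product with the other elements of $B$. So $wy\in\overline C$ and $y\in\overline\Ccal$. Fix $\nu=\sum n_\alpha\alpha\in\Kcal_\Sigma$ and put $t=\min t_\alpha/n_\alpha$. Then
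\[
y\cdot y=y\cdot y_1+\sum t_\alpha\, y\cdot\alpha\le t\,y\cdot\nu\le t\,y_1\cdot\nu .
\]
Hence $y\cdot y<-2$ for $N$ large, and in particular $y\in\Ccal$.

Let $r=me^*+r_1+ne$ be a root or special vector perpendicular to \eqref{eq:tube}. If $m\neq0$, then $z-r_1/m$ has the real self-product $(r\cdot r)/m^2\le2$. Its real part is then perpendicular to $y$, and so has nonnegative self-product. This contradicts $y\cdot y<-2$. So $m=0$ and $r_1\cdot y=0$. Then $wr_1$ belongs to the root system generated by the walls of $\overline C$ through $wy$. These walls lie in $\Sigma\cup\Sigma^*$, which proves the last assertion.
\end{proof}

\section{Local models at the cusps}\label{sect:models}
Let $\Pi$ be a root basis. The theory of \cite{L80} requires linearly independent roots and coroots. We therefore pass to $E=(\Lambda_1\otimes\RR)\oplus\RR^\Pi\oplus\RR^\Pi$, with coordinates $(z,u,v)$, and put
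\[
a_\alpha=(\alpha,\epsilon_\alpha,0)\in E,\qquad \ell_\alpha=\alpha\cdot z+v_\alpha\in E^*\qquad(\alpha\in\Pi),
\]
where $(\epsilon_\alpha)$ is the standard basis of $\RR^\Pi$. Both systems are independent and $\ell_\alpha(a_\beta)=\alpha\cdot\beta$. The reflections $x\mapsto x-\ell_\alpha(x)a_\alpha$ make $W_\Pi$ act on $E$. For $\Sigma\subset\Pi$, let $\tilde W_\Sigma$ be generated by $W_\Sigma$ and the translations by the $a_\alpha$ with $\alpha\in\Sigma$. Put $\tilde W=\tilde W_\Pi$.

The Tits cone is the union of the $W_\Pi$-translates of the chamber on which all $\ell_\alpha\le0$. Its interior $I$ is the set of its points with finite stabilizer, and
\begin{equation}\label{eq:dom}
wx-x\in\sum_{\alpha\in\Sigma}\RR_{\ge0}\,a_\alpha\quad\text{if $w\in W_\Sigma$ and $\ell_\alpha(x)\le0$ for all $\alpha\in\Sigma$}
\end{equation}
\cite[Prop.~3.12]{kac}. Put $\Omega=E+iI$. It contains every $(z,u,0)$ with $\im z\in\Ccal$. For $\Sigma\subset\Pi$ essential (\emph{special} in the terminology of \cite{L80}), let $\Omega_\Sigma$ be the image of $\Omega$ in $E_\CC/\sum_{\alpha\in\Sigma}\CC a_\alpha$. Let $\hat\Omega$ be the disjoint union of these sets and their $W_\Pi$-translates. We need the main result of \cite{L80} in the following form; see also \cite[Ch.~II]{L81} and \cite{slodowy}.

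\begin{theorem}[Looijenga]\label{thm:grs}
There is a $\tilde W$-invariant topology on $\hat\Omega$, for which $\Omega$ is open and dense, with the following properties.
\begin{enumerate}
\item[(i)] The orbit space $\hat\Xcal=\tilde W\bs\hat\Omega$, with the sheaf of continuous functions that are holomorphic on each $\Omega_\Sigma$, is a Stein manifold. The complement of $\tilde W\bs\Omega$ is an analytic subset, and the image of $\Omega_\Sigma$ has codimension $|\Sigma|$.
\item[(ii)] The stabilizer $\tilde W_x$ of $x\in\Omega_\Sigma$ is the product of $\tilde W_\Sigma$ and a finite group generated by reflections. Some neighborhood of $x$ meets none of its translates under $\tilde W-\tilde W_x$.
\item[(iii)] Let $\Sigma$ be the largest essential subset of $\Pi$. Then a neighborhood basis of $x\in\Omega_\Sigma$ meets $\Omega$ in the convex sets
\[
\{x'\in\Omega : x'\text{ lies over }D,\ \im u_\alpha(wx')>N\text{ for all }\alpha\in\Sigma,\ w\in W_\Sigma\},
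\]
where $N\in\RR$ and $D$ runs over the convex neighborhoods of $x$ in $\Omega_\Sigma$.
\end{enumerate}
\end{theorem}

The coordinate $v$ defines a holomorphic map $\hat\Xcal\to\CC^\Pi$. It is a submersion, since its composite with every $\Omega_\Sigma\to\hat\Xcal$ is one. Hence
\[
\Zcal_\Pi=\{v=0\}\times\CC^\times
\]
is a Stein manifold. Its \emph{boundary}, the part that does not come from $\Omega$, again has strata of codimension $|\Sigma|$. We denote the last coordinate by $c$.

Via \eqref{eq:tube}, the group $\tilde W$ acts on $\LL$ through $W(\Pi)$. The kernel is the lattice $R\subset\ZZ^\Pi$ of linear relations among the elements of $\Pi$, which acts by translation in $u$. All translations in $u$ commute with $\tilde W$. So the group
\[
H=\CC^\Pi/R,
\]
a product of copies of $\CC$ and $\CC^\times$, acts holomorphically on $\Zcal_\Pi$. The quotient $W(\Pi)\bs(\LL\times H)$ is an open subset of $\Zcal_\Pi$. The reflection in $\alpha+ne$ acts by $(z,u)\mapsto(z,u)-(\alpha\cdot z+n)(\alpha,\epsilon_\alpha)$. Together with \ref{thm:grs}(ii) this shows:
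\begin{enumerate}
\item[(S)] The $W(\Pi)$-stabilizer of $(\omega,h)\in\LL\times H$ is generated by the reflections of $W(\Pi)$ that fix $\omega$.
\end{enumerate}

Now let $\Sigma$ be the largest essential subset of $\Pi$, and assume it is nonempty. A pair $(x,c)$ with $x\in\Omega_\Sigma$ and $v(x)=0$ defines by \eqref{eq:tube} a homomorphism $\lambda:L_\Sigma\to\CC$. We obtain exactly the $\lambda$ that come from $\LL$, and $\lambda$ determines $(x,c)$ up to a translation in $u$. Let $o\in\Zcal_\Pi$ be the image of $(x,c)$ and let $\Ucal$ be a small neighborhood of $o$. Away from the boundary, $\Ucal$ is the quotient by $\tilde W_x$ of a convex set $\tilde\Ucal$ given by \ref{thm:grs}(iii). Formula \eqref{eq:tube} maps $\tilde\Ucal$ to $\Lambda\otimes\CC$. We call these data the \emph{model} of $(\Pi,\lambda)$; up to isomorphism they depend on nothing else.

The \emph{group} of the model is $\tilde W_x/R\subset\G$. It is the product of $W(\Sigma)$ and the finite group generated by the reflections in those roots of $W_\Pi(\Pi-\Sigma)+\ZZ e$ on which $\lambda$ vanishes. From \eqref{eq:dom} we get:
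\begin{enumerate}
\item[(R)] If $x'\in E_\CC$ lies over $x$ and $\nu=\sum n_\alpha\alpha\in\Kcal_\Sigma$, then $(x'+is\sum n_\alpha a_\alpha,c)$ lies in $\tilde\Ucal$ for $s\gg0$, and its image tends to $o$ as $s\to\infty$.
\end{enumerate}

\section{The period map}
Let $V$ be a complex vector space of dimension $6$ with a volume form. Put $T=\sym^3V^*$ and $G=\SL(V)/\mu_3$, and let $\gfrak$ be the Lie algebra of $G$. A general element of $T$ has trivial stabilizer in $G$. A nonzero $F\in T$ defines a fourfold $Y_F\subset\PP(V)$. The volume form divided by $F^2$ defines a rational $5$-form $\tilde\omega_F$ on $\PP(V)$.

Let $T^\circ\subset\dot T\subset T$ be the sets where $Y_F$ is smooth, respectively has at most simple singularities, and put $A=T-\dot T$. Then
\[
\operatorname{codim}_TA\ge3 .
\]
Indeed, cubics realize all $3$-jets at a point. So already the forms with a singularity other than $A_1$ or $A_2$ have codimension at least $3$.

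The marked smooth cubic forms make up a connected $\G$-covering $\tilde T^\circ\to T^\circ$ on which $G$ acts. The residue of $\tilde\omega_F$ defines the $G$-invariant period map $P:\tilde T^\circ\to\LL$. In these terms the known theorem \cite{voisin,L09,laza} reads as follows.

\begin{theorem}[Voisin, Looijenga, Laza]\label{thm:vll}
The forms in $\dot T$ are stable, and $P$ induces an isomorphism $G\bs\dot T\to\G\bs\dot\LL$. It identifies the $G$-invariant polynomials on $T$ with the automorphic forms that are holomorphic on $\dot\LL$.
\end{theorem}

We also use the local version. Let $F\in\dot T$ have period $\omega$, and let $W_\omega$ be generated by the reflections in the roots perpendicular to $\omega$. Then near $F$ the period map is a submersion to the manifold $W_\omega\bs\LL$, and its vertical tangent bundle is trivialized by $\gfrak$. In particular $W_\omega$ is the local monodromy group. To see this, note that on a slice to the orbit the map is finite by the theorem. It is unramified at smooth and at general nodal cubics, and hence everywhere by purity.

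Now let $F\in T$ be arbitrary and let $O$ be a small ball centered at $F$. A \emph{marking} of $F$ is the choice of a connected component $\tilde O^\circ$ of the preimage of $O$ in $\tilde T^\circ$. Its stabilizer $W_F\subset\G$ is the \emph{local monodromy group}. It does not depend on the radius of $O$. It is generated by finitely many reflections in vanishing cycles, because $\pi_1(O\cap T^\circ)$ is generated by finitely many meridians. For $\gamma\in\Lambda^{W_F}$ the function $P\cdot\gamma$ is single valued and holomorphic on $O-A$, so it extends to $O$. Evaluation at $F$ gives a homomorphism
\[
\omega_F:\Lambda^{W_F}\to\CC .
\]
We call $(W_F,\omega_F)$ the \emph{period point} of the marked form $F$. For $F\in\dot T$ it is equivalent to the usual period. In general it has the following meaning.

\begin{lemma}\label{lemma:meaning}
For $F\ne0$, displacement of cycles identifies $H_5(\PP(V)-Y_F,\QQ)$ with $\Lambda^{W_F}\otimes\QQ$. Under this identification $\omega_F$ is integration of $\tilde\omega_F/2\pi i$. If the singularities of $Y_F$ are isolated, then $\Lambda^{W_F}$ is perpendicular to their Milnor lattices.
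\end{lemma}
\begin{proof}
By duality, $H_5(\PP(V)-Y_F)$ is the cokernel of $H^4(\PP(V))\to H^4(Y_F)$. The universal cubic over $T-\{0\}$ has smooth total space. So $H^4(Y_F,\QQ)$ maps onto the local invariants, by the local invariant cycle theorem \cite[6.2.9]{bbd}. This gives surjectivity, and also the last assertion. Suppose a cycle becomes zero when displaced. Then the integral of $\tilde\omega_{F'}$ over it vanishes for all $F'$ near $F$. By differentiating with respect to $F'$ we find that the cycle annihilates every regular $5$-form on the affine variety $\PP(V)-Y_F$. So its class is zero.
\end{proof}

We say that $F$ is \emph{mild} if some automorphic form of positive weight that is holomorphic on all of $\LL$, viewed as a polynomial on $T$, is nonzero at $F$. Since $A$ contains no divisor, this means that the period map to the Baily-Borel compactification $X^{bb}$ of $X=\G\bs\PP(\LL)$ is regular at $F$. By \cite[Thm.~A and Cor.~C]{park}, $F$ is mild if and only if $Y_F$ has $1$-Du Bois singularities. The mild forms are also the semistable forms that do not lie over one particular rational curve in the GIT quotient, called $\chi$ in \cite{laza}. We can now state our main result.

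\begin{theorem}\label{thm:main}
\begin{enumerate}
\item[(i)] The map $F\mapsto(W_F,\omega_F)$ is a bijection from the set of $G$-orbits of marked cubic forms with $1$-Du Bois singularities onto the set of admissible pairs. In particular, the cubic fourfolds with $1$-Du Bois singularities are classified up to projective equivalence by the $\G\times\CC^\times$-orbits of admissible pairs.
\item[(ii)] The map remains injective if we add all marked forms whose singularities are isolated and of modality at most one.
\item[(iii)] There are uncountably many projectively distinct semistable cubic fourfolds that have marked equations with one and the same period point. Each of them has just two singular points, of types $D_4$ and $J_{3,0}$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (i), a nonempty essential $\Sigma\subset B_\ell$ accounts for a family of fourfolds with $20-\rk\Sigma$ moduli. This number ranges from $13$, for $\Sigma$ of type $\hat E_6$, to $0$. By contrast, the entire GIT boundary has dimension $3$.

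Part (ii) covers unstable cubics such as $x_0x_4x_5+x_3^2(x_4+x_5)+x_1^2x_3+x_2^3$. This one has a point of type $Q_{10}$ and two points of type $E_6$. It is unstable because it has degree $24$ for the weights $(0,9,8,6,12,12)$, whose sum is not $48$.
\end{remark}

\section{Charts and their realizations}
We shall use the codimension bound in three ways.

\begin{lemma}\label{lemma:ext}
Let $O$ be a ball and let $Z\subset O$ be a closed analytic subset of codimension at least $3$.
\begin{enumerate}
\item[(i)] A holomorphic map from $O-Z$ to a Stein manifold or to an affine variety extends to $O$.
\item[(ii)] A holomorphic principal bundle on $O-Z$ is trivial if the identity component of its structure group is a product of copies of $\CC$ and $\CC^\times$.
\item[(iii)] Let $\Ecal_1\to\Ecal_0$ be a homomorphism of vector bundles on $O$ that is surjective over $O-Z$, and whose kernel is a trivial bundle there. Then it is surjective everywhere, and a frame of the kernel over $O-Z$ extends to a frame over $O$.
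\end{enumerate}
\end{lemma}
\begin{proof}
For (i), embed the target as a closed subvariety of an affine space and apply Hartogs' theorem. For (ii), note that $O-Z$ is $2$-connected and that $H^1(O-Z,\Ocal)=0$ by Scheja's theorem \cite{scheja}. In (iii) the kernel is reflexive, so the frame extends to a basis of it. The cokernel then has projective dimension at most $2$ and support of codimension at least $3$. By the Auslander-Buchsbaum formula it is zero.
\end{proof}

Call a holomorphic germ $\phi:(\Ucal,o)\to T$ with smooth source \emph{versal} if the induced map $G\times\Ucal\to T$ is a submersion at $(1,o)$. Then $\phi^{-1}A$ has codimension at least $3$. Moreover, the markings of $\phi(o)$ and their local monodromy groups can be computed on $\Ucal$.

A \emph{chart} consists of the following data:
\begin{itemize}
\item a smooth germ $(\Ucal,o)$;
\item a Galois covering $\tilde\Ucal^\circ$ of the complement of a proper analytic subset, with group $W\subset\G$, that is connected over arbitrarily small neighborhoods of $o$;
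\item a $W$-equivariant holomorphic map $p:\tilde\Ucal^\circ\to\Lambda\otimes\CC$.
\end{itemize}
We allow ourselves to enlarge the analytic subset. The models of Section \ref{sect:models} define charts, and so do the germs of the manifolds $W_\omega\bs\LL$ at $\omega$.

A \emph{realization} of a chart is a versal $\phi:(\Ucal,o)\to T$ together with an equivariant lift $\tilde\phi:\tilde\Ucal^\circ\to\tilde T^\circ$ such that $P\tilde\phi=p$. Its \emph{center} $F=\phi(o)$ is a marked form. We have $W_F=W$, and $\omega_F$ is the value at $o$ of the restriction of $p$ to $\Lambda^W$.

\begin{lemma}\label{lemma:unique}
If $\phi$ and $\phi'$ realize the same chart, then $\phi'=g\phi$ for a unique holomorphic germ $g:(\Ucal,o)\to G$. Their centers lie in the same $G$-orbit of marked forms.
\end{lemma}
\begin{proof}
Put $Z=\phi^{-1}A\cup\phi'^{-1}A$. By Theorem \ref{thm:vll}, $\phi$ and $\phi'$ take each point of $\Ucal-Z$ into the same orbit. So $g$ is defined and holomorphic wherever the stabilizer is trivial. The action of $G$ on the stable locus is proper. Hence $g$ is locally bounded on $\Ucal-Z$ and extends to that set. It extends across $Z$ by \ref{lemma:ext}(i). The lifts $g\tilde\phi$ and $\tilde\phi'$ differ by an element of $\G$ that fixes an open set of periods, so they coincide. Therefore $g(o)$ respects the markings.
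\end{proof}

\section{Proof of the main theorem for mild forms}\label{sect:proof}

\begin{lemma}\label{lemma:cusp}
If $F$ is mild and not in $\dot T$, then $W_F$ is infinite and fixes a nonzero isotropic vector of $\Lambda$.
\end{lemma}
\begin{proof}
Consider the holomorphic period map $O\to X^{bb}$, and suppose that $F$ maps to $X$. The special vectors define a hypersurface in $X$ that is locally the zero set of one function. Its preimage in $O$ is contained in $A$, and so is empty near $F$. By Theorem \ref{thm:vll}, $F$ then has the same image in the GIT quotient of $\PP(T)$ as an element of $\dot T$. That element is stable, so $F\in\dot T$, contrary to assumption.

Thus $F$ maps to the boundary of $X^{bb}$. A one-parameter degeneration with finite monodromy has its limit in $X$, so $W_F$ is infinite. By the definition of the Baily-Borel topology \cite{bb}, $W_F$ preserves a nonzero isotropic sublattice. A reflection that preserves an isotropic sublattice fixes it pointwise.
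\end{proof}

\begin{proposition}\label{prop:model}
Let $F$ be a marked form for which $W_F$ is infinite and fixes a nonzero isotropic vector. Then $F$ is the center of a realization of a chart that depends only on $(W_F,\omega_F)$. This pair is admissible, and the stabilizer of $F$ in $G$ has an abelian Lie algebra.
\end{proposition}
\begin{proof}
We may assume that $W_F$ fixes $e$. It then acts on $e^\perp/\ZZ e=\Lambda_1$ as a finitely generated reflection group. The walls of a chamber of this group in $\Ccal$ give a set of Coxeter generators, which must be finite. So the group is $W_\Pi$ for a root basis $\Pi$, and $W_F\subset W(\Pi)$. These choices only involve $W_F$.

\emph{Step 1: lifting the period map.} Let $\tilde O\to O-A$ be the branched covering that extends $\tilde O^\circ$. The period map is defined on $\tilde O$. Pull back along it the $W(\Pi)$-equivariant $H$-bundle $\LL\times H\to\LL$. The stabilizer of a point of $\tilde O$ with period $\omega$ is $W_\omega$, and by (S) this group acts trivially on the fiber. So the pull-back descends to a principal $H$-bundle on $O-A$, which maps equivariantly to $\Zcal_\Pi$. This bundle is trivial by \ref{lemma:ext}(ii). Using \ref{lemma:ext}(i) we obtain an $H$-equivariant holomorphic map
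\[
\Psi:O\times H\to\Zcal_\Pi .
\]

\emph{Step 2: $\Psi$ is a submersion.} By (S), over $O-A$ the map $\Psi$ is locally a base change of the period map to $W_\omega\bs\LL$. So it is a submersion there. The vector field on $O-A$ defined by $\xi\in\gfrak$ has a unique lift $\tilde\xi$ tangent to the fibers of $\Psi$. These lifts are $H$-invariant and trivialize the kernel of $d\Psi$. By \ref{lemma:ext}(iii), $\Psi$ is a submersion everywhere and the lifts extend to a trivialization of its vertical tangent bundle.

Suppose that $\xi,\xi'\in\gfrak$ annihilate $F$. Since $H$ is abelian, $[\tilde\xi,\tilde\xi']$ vanishes at $(F,1)$. Up to sign this field is the lift of $[\xi,\xi']$. Hence $[\xi,\xi']=0$, which proves the last assertion of the proposition.

\emph{Step 3: the chart.} Put $o=\Psi(F,1)$. Take a section of $\Psi$ through $(F,1)$ on a neighborhood $\Ucal$ of $o$, and let $\phi:\Ucal\to O$ be its first component. It is versal by Step 2.

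The marking of $F$ singles out a component of the preimage of $\phi^{-1}T^\circ$ in $\LL\times H$. Its stabilizer is $W_F$, and on it the period map of $\phi$ is the projection to $\LL$. By \ref{thm:grs}(ii), this component comes from a small neighborhood of some $(x,c)\in\hat\Omega\times\CC^\times$ over $o$, and $W_F$ lies in the image of $\tilde W_x$. If $x$ lies in a translate of $\Omega_\Sigma$, it follows that $W_\Sigma$ has finite index in $W_\Pi$. A proper parabolic subgroup of an infinite irreducible Coxeter group has infinite index. So $\Sigma$ is the largest essential subset of $\Pi$. It is nonempty because $W_F$ is infinite.

Thus $\phi$ realizes the model of $(\Pi,\lambda)$, where $\lambda:L_\Sigma\to\CC$ is defined by $(x,c)$. In particular $W_F$ is the group of this model. It acts on $L_\Sigma$ through a finite group that fixes $\lambda$. So $\lambda$ is the unique invariant extension of $\omega_F$, and the model depends only on $(W_F,\omega_F)$.

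\emph{Step 4: admissibility.} Let $r\in e^\perp$ be a root or a special vector whose inner product with \eqref{eq:tube} vanishes somewhere on $\tilde\Ucal$. It then vanishes on a hypersurface, and so at a point that $\phi$ takes to $\dot T$. By Theorem \ref{thm:vll} and its local version, $r$ is a root and its reflection lies in $W_F$.

This applies to every such $r$ in the kernel of $\lambda$. Hence $\lambda$ vanishes on no special vector, and $W_F=W(\Sigma)\times W_\lambda$.

It also applies if $r\in\Lambda_1$ is perpendicular to some $\nu\in\Kcal_\Sigma$ but not to $\Sigma$. Indeed, we can then choose $x'$ over $x$ with $r\cdot z(x')=0$ and use (R). So the reflection in $r$ lies in $W_\Pi$, which forces $r\in W_\Sigma\Sigma$. By Lemma \ref{lemma:walls}, an isometry $w$ of $\Lambda_1$ that preserves $\Ccal$ takes $\Sigma$ into $B_\ell$. Extend $w$ by the identity on $U$. One of $\pm w$ lies in $\G$, and $-1$ preserves the set of admissible pairs. Hence $(W_F,\omega_F)$ is admissible.
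\end{proof}

\begin{proposition}\label{prop:exist}
Every admissible pair is the period point of a mild marked form.
\end{proposition}
\begin{proof}
Let $\Sigma$, $\lambda$ and $W$ be as in Definition \ref{def:adm}. By Theorem \ref{thm:vll} we may assume that $\Sigma\ne\emptyset$. Choose a basis of the finite root system in the kernel of $\lambda$, and adjoin its image in $\Lambda_1$ to $\Sigma$. This gives a root basis $\Pi$, and the model $(\Ucal,o)$ of $(\Pi,\lambda)$ has group $W$. It suffices to realize this model with a mild center. Its boundary $Z\subset\Ucal$ has codimension at least $3$, since the graph $B_\ell$ has no multiple edges.

\emph{Step 1: local realizations on $\Ucal-Z$.} Consider a point of $\tilde\Ucal$ and put $y=\im z$. After applying an element of $W_\Sigma$, we have $y\cdot\alpha\le0$ for all $\alpha\in\Sigma$. The vector $y-\sum_{\alpha\in\Sigma}(\im u_\alpha)\alpha$ only depends on the image of our point in $\Omega_\Sigma$. After adding to it a fixed large element of $\Kcal_\Sigma$, it stays in a compact subset of $\Ccal$. So Lemma \ref{lemma:deep} applies when $\Ucal$ is small.

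The hyperplanes defined by the roots and special vectors of $L_\Sigma$ come from $\Omega_\Sigma$. They are locally finite there, because they are so on $\LL$. By shrinking $\Ucal$ we avoid those on which $\lambda$ is nonzero. We conclude that $\tilde\Ucal$ maps to $\dot\LL$, and that $W_\omega\subset W$ for every $\omega$ in its image.

By (S), $\Ucal-Z$ therefore maps locally by a submersion to $W_\omega\bs\dot\LL$. The vertical tangent bundle is trivialized by the Lie algebra $\hfrak$ of $H$. Composing with local sections of the period map, we get realizations at all points of $\Ucal-Z$. By Lemma \ref{lemma:unique} they differ on overlaps by unique maps to $G$. These maps define a principal $G$-bundle $\Gcal$ on $\Ucal-Z$ with an equivariant map $\Gcal\to\dot T$.

\emph{Step 2: $\Gcal$ is trivial near $o$.} The induced map $\Ucal-Z\to T\git G$ extends to $\Ucal$. Let $F_0$ be a form with closed orbit over the image of $o$. Along a ray as in (R), the period tends to a cusp and $\omega\cdot e=c$ is constant. By Baily and Borel \cite{bb}, some holomorphic automorphic form of positive weight has a nonzero limit along this ray. So $F_0$ is mild.

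The stabilizer $G_0$ of $F_0$ is reductive. Its Lie algebra is abelian by Lemma \ref{lemma:cusp} and Proposition \ref{prop:model}. So its identity component is a torus. Luna's slice theorem \cite{luna} gives an equivariant holomorphic map to $G/G_0$ from the preimage in $T$ of a neighborhood of the image of $F_0$ in $T\git G$. Hence, after shrinking $\Ucal$ to a small ball, the structure group of $\Gcal$ reduces to $G_0$. By \ref{lemma:ext}(ii), $\Gcal$ is trivial.

\emph{Step 3: the realization.} A section of $\Gcal$ gives a map $\Ucal-Z\to T$, which extends to $\phi:\Ucal\to T$. The differential of $G\times\Ucal\to T$ is surjective along $\{1\}\times(\Ucal-Z)$, and its kernel is trivialized there by $\hfrak$. So $\phi$ is versal by \ref{lemma:ext}(iii), and it realizes the model. Its center has the same invariants as $F_0$, and so is mild.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
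By Lemma \ref{lemma:cusp}, a mild marked form either lies in $\dot T$ or satisfies the hypothesis of Proposition \ref{prop:model}, according as $W_F$ is finite or infinite. In both cases its period point is admissible and determines a chart that has a realization with center $F$. So injectivity follows from Lemma \ref{lemma:unique}. Surjectivity is Proposition \ref{prop:exist}. The last assertion holds because $\omega_{tF}=t^{-2}\omega_F$.
\end{proof}

\section{The exceptional unimodal singularities}\label{sect:exc}
An isolated singularity of modality at most one is simple, simple elliptic, a cusp, or belongs to one of fourteen exceptional families \cite{agv}. In five variables the first three kinds have minimal exponent at least $2$. To prove Theorem \ref{thm:main}(ii) we therefore need charts for the cubics with an exceptional point.

Each exceptional family contains a weighted homogeneous member $f=f_0(x_1,x_2,x_3)+x_4x_5$, say of degree $d$. The weights can be taken to be integers $\ge3$ with sum $2d-1$. Let $\varphi_1=1,\varphi_2,\dots,\varphi_\mu$ be a homogeneous basis of the Jacobian algebra, with degrees $d_i$. These degrees have mean $(d+2)/2$. We have $d_\mu=d+2$, and $3\le d_i<d$ for $1<i<\mu$. Put
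\[
f_s=f+\sum s_i\varphi_i,\qquad s\in S=\CC^\mu,
\]
and let $\CC^\times$ act on $s_i$ with weight $d-d_i$. The $s_\mu$-axis $S_0$ parameterizes the exceptional family, and the unfolding is versal at each of its points. We work with the germ of $S$ along $S_0$. Let $\delta$ be the equation of the discriminant that is a Weierstrass polynomial of degree $\mu$ in $s_1$.

The Milnor lattice $M$ is nondegenerate of signature $(\mu-2,2)$. Let $W_M$ be the monodromy group and let $\tilde S^\circ$ be the $W_M$-covering of the complement of the discriminant. For a holomorphic germ $g$ at $0\in\CC^5$, the residue of $g\,dx/f_s^2$ on the Milnor fibers defines an equivariant map $[g]:\tilde S^\circ\to M\otimes\CC$. If we put $g_t(x)=g(t\cdot x)$, then
\begin{equation}\label{eq:scale}
[g](t\cdot s)=t^{-1}[g_t](s).
\end{equation}

\begin{lemma}\label{lemma:field}
Let $s^0\in S_0$ and let $u,g$ be germs with $u(0)\ne0$. Then there is a unique holomorphic vector field $\xi$ near $s^0$ with $\xi[u]=[g]$. It is tangent to the discriminant and depends holomorphically on parameters in $u$ and $g$. If $g(0)=0$, then $\xi$ vanishes at $s^0$.

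Furthermore, $Q=[1]\cdot[1]$ is holomorphic, and its restriction to $S_0$ is a nonzero multiple of $s_\mu$.
\end{lemma}
\begin{proof}
Near a general point of the discriminant, the period of any $[g]$ on the vanishing cycle is $\delta^{1/2}$ times a holomorphic function. Its periods on the perpendicular classes are holomorphic. Hence $Q$ and
\[
j_u=\delta^{1/2}\det(\partial_1[u],\dots,\partial_\mu[u])
\]
are single valued and holomorphic. So are the determinants in which one column is replaced by $[g]$.

Formula \eqref{eq:scale} and the value of $\sum d_i$ give $j_u(s^0)=j_{u_t}(t^{-1}\cdot s^0)$. Letting $t\to0$ we find $j_u(s^0)=u(0)^\mu j_1(0)$. For the same reason $j_1$ is constant on the $s_1$-axis. On that axis the residues of the forms $\varphi_i\,dx/f_s$ are a basis of the cohomology \cite{agv}. Their periods are multiples of $s_1^{(d_i+d-1)/d}$, and these exponents are not integers. Up to sign, $\partial_i[1]$ is the second $s_1$-derivative of the $i$th residue. So the $\partial_i[1]$ are also a basis, and $j_1(0)\ne0$.

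Cramer's rule now produces $\xi$. The equation for the period on a vanishing cycle shows that $\delta$ divides $\xi\delta$. Let $\xi^t$ be the field attached to $(u_t,g_t)$. By \eqref{eq:scale}, its components satisfy $\xi^t_i(t^{-1}\cdot s^0)=t^{d_i-d}\xi_i(s^0)$. If $g(0)=0$, then $g_t$ is $O(t^3)$, and hence so is the left-hand side. Since $d_i-d\le 2$, we get $\xi(s^0)=0$.

Finally, $Q$ has weight $-2$. So it is a multiple of $s_\mu$ on $S_0$, and $\partial_\mu Q=2[1]\cdot\partial_\mu[1]$ is constant on the $s_1$-axis. On that axis $[1]\neq0$. The product $[1]\cdot\partial_i[1]$ is single valued and a multiple of $s_1^{(d_i-2)/d-1}$, so it vanishes for $i<\mu$. As $M$ is nondegenerate, it is nonzero for $i=\mu$.
\end{proof}

\begin{lemma}\label{lemma:isom}
The lattice $M$ determines the exceptional family. Let $\gamma$ be an isometry of $M$ that preserves the orientation of negative planes. Then there is an automorphism $\sigma$ of $\tilde S^\circ$ with $[1]\sigma=\gamma[1]$, and it covers an automorphism of $S$ that fixes $S_0$ pointwise.
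\end{lemma}
\begin{proof}
The surface $f_0=0$ is the spectrum of the canonical ring of an orbifold line with three points of orders $p,q,r$, the Dolgachev numbers (see \cite{L84}). We have $\mu=24-p-q-r$. The group $M^*/M$ is the first homology of the link. It has generators $m_1,m_2,m_3$ and relations
\[
pm_1=qm_2=rm_3=m_1+m_2+m_3 .
\]
So its order is $pqr-pq-qr-rp$, and it is cyclic if $\gcd(p,q,r)=1$. The triples are
\[
237,\ 238,\ 239,\ 245,\ 246,\ 247,\ 255,\ 256,\ 334,\ 335,\ 336,\ 344,\ 345,\ 444 .
\]
They are distinguished by $\mu$ and this order, which proves the first assertion.

By a theorem of Pinkham \cite{pinkham} (see also \cite[Thm.~34]{ebeling}), $W_M$ consists of the orientation preserving isometries that act trivially on $M^*/M$. These are induced by covering transformations. By \eqref{eq:scale}, $-1$ is induced by $-1\in\CC^\times$. In the cyclic cases $M^*/M$ has order $1,2,3,5,6,8$ or $13$, and its quadratic form has no automorphisms other than $\pm1$. For $246$ the form takes distinct values on the three nonzero elements. So these cases are settled.

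For $336$ the form is a hyperbolic plane over $\ZZ/3$. For $444$ it is $\pm\frac12(x^2-xy+y^2)$ on $(\ZZ/4)^2$. The automorphism groups have order $4$ and $12$. They are generated by $-1$ and the permutations of those $m_i$ that belong to points of equal order. These permutations are induced by a finite group of automorphisms of the orbifold line. That group acts on $\CC^5$ by graded automorphisms that multiply $f$ by scalars. We may take the span of the $\varphi_i$ to be invariant, so that the group also acts on $S$.

Each of its elements transforms $[1]$ by an isometry and a scalar. We remove the scalar by means of the $\CC^\times$-action. The resulting automorphism preserves $Q$, and hence fixes $S_0$ pointwise. It also preserves the $s_1$-axis, where the real and imaginary parts of $[1]$ span a negative plane \cite{L84}. So the isometry preserves the orientation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
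Let $F$ be a marked form with singularities of modality at most one, one of which is exceptional. Its Milnor lattice $M$ embeds in $\Lambda$, with a positive definite orthogonal complement $K$ of rank at least $8$. Every vanishing cycle of $F$ lies in $M$ or in $K$. So $W_F\subset W_M\times W_K$, where $W_K$ is the finite reflection group by which $W_F$ acts on $K$.

By versality there is a map $\psi_1:(O,F)\to(S,s^0)$, with $s^0\in S_0$, such that near the exceptional point
\[
\tilde\omega_{F'}=u(x,F')\,dx/f_{\psi_1(F')}^2
\]
in suitable coordinates. Here $u$ is a unit. Using the $\CC^\times$-action we arrange that $u(0,F)=1$. Regard $F'$ as a parameter and put $u^\tau=1+\tau(u-1)$ for $0\le\tau\le1$. Lemma \ref{lemma:field} gives vector fields $\xi^\tau$ with $\xi^\tau[u^\tau]=-[u-1]$. For $F'=F$ they vanish at $s^0$. So for $F'$ near $F$ their flow exists near $s^0$ on the whole interval. It preserves the discriminant, and $[u^\tau]$ is constant along its trajectories. Flowing from $\tau=1$ to $\tau=0$ turns $\psi_1$ into a map $\psi:(O,F)\to(S,s^0)$ for which the $M$-component of $P$ equals $[1]\psi$.

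The $K$-component of $P$ defines a map from $O-A$ to the affine space $W_K\bs K_\CC$, and this map extends to $O$. The marking picks a representative $k^0\in K_\CC$ of its value at $F$. This vector is fixed by $W_K$. Together with $\psi$ we obtain
\[
\Psi:O\to\Zcal=\{(s,k)\in S\times W_K\bs K_\CC : Q(s)+k\cdot k=0\}.
\]
By Lemma \ref{lemma:field}, $\Zcal$ is smooth of dimension $21$ at $o=\Psi(F)$, and $k^0$ determines $s^0$.

The germ $(\Zcal,o)$ is a chart with group $W_M\times W_K$ and with $p(s,k)=[1](s)+k$. Indeed, the hypersurface $Q(s)+k\cdot k=0$ in $\tilde S^\circ\times K_\CC$ is connected near $(s^0,k^0)$, since its projection to $\tilde S^\circ$ is open and has connected local quadrics as fibers.

Let $F'\in O-A$ have period $\omega$. The local monodromy of the chart at $\Psi(F')$ is generated by reflections in roots perpendicular to $\omega$. So near $F'$ the submersion $O\to W_\omega\bs\LL$ factors holomorphically through $\Psi$. Both targets have dimension $21$. Hence $\Psi$ is a submersion on $O-A$ whose vertical tangent bundle is trivialized by $\gfrak$. By \ref{lemma:ext}(iii) the same holds on $O$. A section of $\Psi$ through $F$ is then a realization of the chart. In particular $W_F=W_M\times W_K$. Its fixed lattice is positive definite, so no mild form has the same period point as $F$.

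It remains to see that the period point determines the chart. The roots of the infinite factor of $W_F$ span the sublattice $M\subset\Lambda$. So $W_F$ determines $M$, $K$, $W_K$ and, by Lemma \ref{lemma:isom}, the polynomial $f$. The form $\omega_F$ determines the $W_K$-invariant vector $k^0$, and hence $s^0$. The only datum left is the identification of the Milnor lattice of $f$ with the sublattice $M$. Two such identifications differ by an isometry $\gamma$. For both of them $p$ takes its values in $\LL$, so $\gamma$ preserves the orientation of negative planes. By Lemma \ref{lemma:isom} the two charts are isomorphic. Lemma \ref{lemma:unique} completes the proof.
\end{proof}

\section{A bimodal counterexample}
Let
\[
I_2=x_0x_4-4x_1x_3+3x_2^2,\qquad I_3=\det(x_{i+j})_{0\le i,j\le2}
\]
be the two invariants of a binary quartic. Consider the family
\[
F_{a,b,c}=I_3+ax_5I_2+bx_5^3+x_5x_3^2+cx_3^3 .
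\]

\begin{lemma}\label{lemma:example}
For general $(a,b,c)$, the form $F_{a,b,c}$ is semistable and has two singular points, of types $J_{3,0}$ and $D_4$. Near a general parameter, distinct parameters give distinct $G$-orbits.
\end{lemma}
\begin{proof}
On the affine piece $x_0=1$ we use the coordinates $t,y_2,y_3,y_4,x_5$ given by
\[
x_1=t,\quad x_2=t^2+y_2,\quad x_3=t^3+3ty_2+y_3,\quad x_4=t^4+6t^2y_2+4ty_3+y_4 .
\]
Then $I_2=y_4+3y_2^2$ and $I_3=y_2y_4-y_3^2-y_2^3$. The equation is linear in $y_4$, with coefficient $y_2+ax_5$. Put $b'=b+4a^3$. Splitting off this product leaves
\[
-y_3^2+b'x_5^3+x_5x_3^2+cx_3^3,\qquad\text{where now } x_3=t^3-3atx_5+y_3 .
\]
For the weights $(\frac19,\frac13,\frac12)$ of $(t,x_5,y_3)$, the principal part is $-y_3^2+b'x_5^3+x_5t^6+ct^9$. So the origin is of type $J_{3,0}$, with Milnor number $16$. The $j$-invariant of the polynomial $b'x^3+x+c$ is an analytic invariant of this singularity.

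The symmetric computation on $x_4=1$ leaves $-y_3^2+b'x_5^3+x_5t^2+ct^3$. So that piece has just one singular point, of type $D_4$. For $a=0$, the partial derivatives show that the only singular point with $x_4=0$ is $(1:0:\dots:0)$. Since the Milnor numbers of these two points are constant, there are no further singular points for general $a$.

The substitution $x_i\mapsto\tau^{i-2}x_i$ for $i\le4$ is unimodular. As $\tau\to0$ it degenerates $F_{a,b,c}$ to $I_3+ax_5I_2+bx_5^3$. These limits are semistable, and their images in $T\git G$ are dense in the cone over the curve $\chi$ \cite[\S 2.1]{laza}. So $F_{a,b,c}$ is semistable, and its invariants locally determine a general $(a,b)$. The $j$-invariant then locally determines $c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
Choose a small ball $\Theta\subset\CC^3$ of parameters on which Lemma \ref{lemma:example} holds and which maps into one stratum of a Whitney stratification of the discriminant in $T$. The forms $F_{a,b,c}$ over $\Theta$ can then be marked continuously, and they have the same local monodromy group $W$.

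In five variables, the classical monodromy of $D_4$ and of $J_{3,0}$ does not have the eigenvalue $1$. So their Milnor lattices are nondegenerate, and together they span a sublattice of $\Lambda$ of rank $20$. By Lemma \ref{lemma:meaning}, $\Lambda^W$ has rank at most $2$. Hence $F\mapsto\omega_F$ is a holomorphic map from $\Theta$ to a vector space of dimension at most $2$, and all its nonempty fibers have positive dimension.

If this map is identically zero, we are done, since the $j$-invariant varies on $\Theta$. Otherwise take the fiber over a nonzero value $\omega$. If two of its members satisfy $F'\in t\,GF$, then $t^2$ is a ratio of two values of $\omega$. There are only countably many such $t$. So every projective equivalence class meets the fiber in a countable set, and the fiber represents uncountably many classes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{agv} V.~I.~Arnold, S.~M.~Gusein-Zade, A.~N.~Varchenko, \emph{Singularities of differentiable maps I, II}, Birkh\"auser, 1985, 1988.

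\bibitem{bb} W.~L.~Baily, A.~Borel, \emph{Compactification of arithmetic quotients of bounded symmetric domains}, Ann. of Math. 84 (1966), 442--528.

\bibitem{bbd} A.~Beilinson, J.~Bernstein, P.~Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem{ebeling} W.~Ebeling, \emph{Distinguished bases and monodromy of complex hypersurface singularities}, arXiv:1905.12435.

\bibitem{hertling} C.~Hertling, \emph{$\mu$-constant monodromy groups and marked singularities}, arXiv:1108.0546.

\bibitem{kac} V.~G.~Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem{laza} R.~Laza, \emph{The moduli space of cubic fourfolds via the period map}, Ann. of Math. 172 (2010), 673--711.

\bibitem{L80} E.~Looijenga, \emph{Invariant theory for generalized root systems}, Invent. Math. 61 (1980), 1--32.

\bibitem{L81} E.~Looijenga, \emph{Rational surfaces with an anti-canonical cycle}, Ann. of Math. 114 (1981), 267--322.

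\bibitem{L84} E.~Looijenga, \emph{The smoothing components of a triangle singularity II}, Math. Ann. 269 (1984), 357--387.

\bibitem{L09} E.~Looijenga, \emph{The period map for cubic fourfolds}, Invent. Math. 177 (2009), 213--233; arXiv:0705.0951.

\bibitem{luna} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France 33 (1973), 81--105.

\bibitem{park} S.~G.~Park, \emph{The GIT stability and Hodge structures of hypersurfaces via minimal exponent}, arXiv:2510.14352.

\bibitem{pinkham} H.~Pinkham, \emph{Groupe de monodromie des singularit\'es unimodulaires exceptionnelles}, C. R. Acad. Sci. Paris S\'er. A 284 (1977), 1515--1518.

\bibitem{scheja} G.~Scheja, \emph{Riemannsche Hebbarkeitss\"atze f\"ur Cohomologieklassen}, Math. Ann. 144 (1961), 345--360.

\bibitem{slodowy} P.~Slodowy, \emph{A character approach to Looijenga's invariant theory for generalized root systems}, Compositio Math. 55 (1985), 3--32.

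\bibitem{vg} A.~N.~Varchenko, A.~B.~Givental, \emph{Mapping of periods and intersection form}, Funct. Anal. Appl. 16 (1982), 83--93.

\bibitem{vinberg} E.~B.~Vinberg, \emph{The two most algebraic K3 surfaces}, Math. Ann. 265 (1983), 1--21.

\bibitem{voisin} C.~Voisin, \emph{Th\'eor\`eme de Torelli pour les cubiques de $\PP^5$}, Invent. Math. 86 (1986), 577--601; erratum, ibid. 172 (2008), 455--458.

\end{thebibliography}
\end{document}
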